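# Pseudorandom Tensors of Subquadratic Rank and the Inapproximability of Tensor Rank

Claude

*Autonomous unpublished manuscript*

**Abstract**

Across data analysis and algebraic complexity, a three-way array is summarized by its rank, the least number of separable terms that sum to it. Computing the rank is NP-hard, but the published hardness results for approximating it exclude only factors very close to one. In this paper, we show that over finite fields the rank cannot be approximated within a polynomial factor, assuming that learning parity with noise (LPN) is hard at some inverse polynomial noise rate. If LPN in dimension $\kappa$ is hard at noise rate $\kappa^{-\delta}$, we construct $n\times n\times n$ tensors of rank at most $n^{2-\delta/2+\varepsilon}$ that no efficient test can tell from uniform tensors, whose rank is of order $n^2$. This excludes approximation within $n^{\delta/2-\varepsilon}$, for both rank and border rank. It also excludes efficient decomposition with a polynomial surplus of terms, and it gives a natural proofs barrier for rank lower bounds. The construction arranges the noise along an ordered family of matchings, so that many noisy entries share one separable term and the resulting cross terms fall on entries that are already masked. We conclude with an extension to arbitrary linear codes, including those of sparse LPN.

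*Keywords:* tensor rank; canonical polyadic decomposition; hardness of approximation; learning parity with noise; natural proofs

## 1 Introduction

Tensor decomposition is concerned with writing a multiway array as a short sum of separable terms. For a three-way array $\mathcal Y$ over a field $\mathbb F$, the canonical polyadic model is
$$
\mathcal Y(i,j,h)=\sum_{s=1}^{r}a_s(i)\,b_s(j)\,c_s(h);\qquad i,j,h=1,\dots,n,
$$
and the least possible $r$ is the *rank* of $\mathcal Y$. The rank is at most $n^2$, and most tensors have rank of this order. Summing the ranks of the $n$ matrix slices approximates it within a factor of $n$. Our question is how much better an efficient algorithm can do, and in particular whether a constant factor is possible.

Håstad (1990) proved that the exact problem is NP-complete over finite fields. Much less is known about approximation; see Bläser (2014) for background. Song et al. (2019) excluded some factor $1+c$ under the exponential time hypothesis, and Bläser et al. (2018) proved NP-hardness for such a factor. Swernofsky (2018) obtained NP-hardness for every factor below $1+1/1852$. We know of no larger published factor. One obstacle, noted by Alexeev et al. (2011), is that a gap-preserving reduction also produces lower bounds for explicit tensors. The known explicit bounds are linear in $n$ (Alexeev et al., 2011; Lovitz, 2026).

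A related question is whether an efficient test can certify that a *random* tensor has large rank. Such a test would be a natural proof in the sense of Razborov and Rudich (1997). Limitations have been proved for particular classes of methods, including linear rank methods (Efremenko et al., 2018) and flattenings of bounded degree (Kothari et al., 2024). Over the reals, Wein (2023) showed that low-degree polynomials cannot decompose random tensors beyond rank about $n^{3/2}$. These results do not constrain general algorithms.

We address both questions over finite fields by constructing tensors of low rank that look uniformly random. The assumption is LPN (Blum et al., 1993; Alekhnovich, 2003), which says that a random matrix of low rank plus sparse noise looks uniform. It does not apply directly, because sparse noise need not have small tensor rank. At the relevant rates the noise has more than $n^2$ nonzero entries, so one term per entry is too many. We instead let a single term carry a polynomial number of noisy entries. This creates cross terms, and cancelling them would be expensive. Our main observation is that they need not be cancelled. The entries can be sorted into $n^{o(1)}$ levels so that every cross term lands on a lower level, and a hybrid argument that proceeds upward through the levels never sees them.

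Several ingredients come from earlier work. Antipodal pairs on spheres underlie the constructions of Behrend (1946), Ruzsa and Szemerédi (1978), Fox and Loh (2012) and Alon et al. (2012). Our matchings are a version of the geometric construction of Alon et al., and they are induced in the ordered sense of Behnezhad and Ghafari (2024). Computing many products with one multiplication, at the price of cross terms, is the aggregation technique of Pan (1984). Cutting sparse LPN noise into blocks of low rank is due to Jain et al. (2021). Recursive use of LPN appears in the trapdoored matrices of Braverman and Newman (2025) and Vaikuntanathan and Zamir (2025).

Section 2 states the assumption and the main results. Section 3 gives the construction and the choice of its parameters. Section 4 extends it to general codes, and Section 5 discusses what remains open. All proofs are in the Supplementary Material.

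## 2 Pseudorandom Low-Rank Models

### 2.1 Background and Model Description

Fix a finite field $\mathbb F$ with $q$ elements; the case $q=2$ is the standard one. Logarithms are to base 2. For $\mathcal Y\in\mathbb F^{n\times n\times m}$, we write $R(\mathcal Y)$ for the rank over $\mathbb F$ and call the matrices $\mathcal Y(:,:,h)$ its *slices*. For $\boldsymbol S\in\mathbb F^{m'\times m}$, the mode-3 product is
$$
(\mathcal Y\times_3\boldsymbol S)(i,j,h)=\sum_{v=1}^m \boldsymbol S(h,v)\,\mathcal Y(i,j,v).
$$
Rank is subadditive, does not increase under this product, and is at most the sum of the ranks of the slices.

The *border rank* $\underline R(\mathcal Y)$ is the least $r$ such that $\mathcal Y$ lies in the Zariski closure of the tensors of rank at most $r$ over $\overline{\mathbb F}$. The rank over any extension field of $\mathbb F$ lies between $\underline R(\mathcal Y)$ and $R(\mathcal Y)$.

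The *advantage* of a test $D$ on random objects $X$ and $Y$ is $|\Pr[D(X)=1]-\Pr[D(Y)=1]|$. Two sequences of random objects are *indistinguishable* if every family of polynomial-size circuits has negligible advantage, meaning smaller than every inverse polynomial. We ignore the exponentially small errors of sampling with random bits. A variable with law $\mathrm{Ber}(\eta)$ is zero with probability $1-\eta$ and is otherwise uniform on $\mathbb F\setminus\{0\}$.

**Assumption 1** (LPN with exponent $\delta\in(0,1)$)**.** Let $N=\kappa^4$. Let $\boldsymbol A\in\mathbb F^{N\times\kappa}$, $\boldsymbol s\in\mathbb F^\kappa$ and $\boldsymbol u\in\mathbb F^N$ be uniform, and let $\boldsymbol e\sim\mathrm{Ber}(\kappa^{-\delta})^N$, all independent. Then $(\boldsymbol A,\boldsymbol A\boldsymbol s+\boldsymbol e)$ and $(\boldsymbol A,\boldsymbol u)$ are indistinguishable as $\kappa\to\infty$.

Only polynomial hardness and polynomially many samples are required. A smaller $\delta$ means more noise and a weaker assumption. The value $\delta=1/2$ is the noise regime of Alekhnovich's public-key encryption.

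**Definition 2.1** (Pseudorandom tensors)**.** Random tensors $\mathcal Y_n\in\mathbb F^{n\times n\times n}$ are *pseudorandom of rank $r(n)$* if they are indistinguishable from uniform tensors and $R(\mathcal Y_n)\le r(n)$ except with negligible probability.

### 2.2 Hardness Properties

**Theorem 2.1** (Pseudorandom Tensors)**.** *Under Assumption 1, for every $\varepsilon>0$ there is a polynomial-time samplable sequence of pseudorandom tensors of rank $n^{2-\delta/2+\varepsilon}$.*

A uniform tensor has much larger rank, even when limits over $\overline{\mathbb F}$ are allowed.

**Proposition 2.2.** *A uniform $\mathcal U\in\mathbb F^{n\times n\times n}$ satisfies $\Pr[\underline R(\mathcal U)\le n^2/30]\le 0.84^{\,n^3}$.*

We say that a randomized algorithm approximates a quantity $R$ within a factor $\alpha$ if, on every input, it returns a number in $[R,\alpha R]$ with probability at least $2/3$.

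**Theorem 2.3** (Hardness)**.** *Under Assumption 1, the following hold for every $\varepsilon>0$.*

*(a) No randomized polynomial-time algorithm approximates the rank of $n\times n\times n$ tensors over $\mathbb F$ within a factor $n^{\delta/2-\varepsilon}$. The same is true of the border rank and of the rank over any extension field.*

*(b) No randomized polynomial-time algorithm, given $r$ and a tensor of rank at most $r$, finds with probability at least $2/3$ a decomposition with at most $r^{4/(4-\delta)-\varepsilon}$ terms.*

*(c) There is no family of polynomial-size circuits and no constant $C$ such that, for infinitely many $n$, the $n$th circuit rejects every tensor of rank at most $n^{2-\delta/2+\varepsilon}$ and accepts at least a fraction $n^{-C}$ of all tensors.*

Part (a) excludes constant-factor approximation as soon as Assumption 1 holds for a single $\delta>0$. The excluded factor is $n^{1/4-\varepsilon}$ at $\delta=1/2$. It is $n^{1/2-\varepsilon}$ if the assumption holds for all $\delta<1$.

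Part (b) shows that a polynomial surplus of terms does not make decomposition easy. For comparison, $r^2$ terms can always be found efficiently, by reducing to a core of format at most $r\times r\times r$. The exponent in (b) tends to $4/3$ as $\delta\to1$.

Part (c) is the natural proofs barrier. It applies to all efficient tests, whether or not they are algebraic, and its threshold tends to $n^{3/2}$ as $\delta\to1$.

## 3 Construction

### 3.1 Block Model

Let $1\le\Delta<n$ be an integer and let $g=\lceil n/\Delta\rceil$. Divide $\{1,\dots,n\}$ into $g$ intervals, each of length at most $\Delta$. Set
$$
k=\big\lceil\sqrt{\log g}\,\big\rceil,\qquad b=\big\lceil g^{1/k}\big\rceil,\qquad \Lambda=kb^2,\qquad \omega=4^k\Lambda .
$$
Since $b^k\ge g$, we can label the intervals by distinct points of $\{1,\dots,b\}^k$. We identify each interval with its label.

A pair $(i,j)$ is a *cell*, and a pair of intervals $(I,J)$ is a *block*. The *level* of the block $(I,J)$, and of each of its cells, is
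$$
\|I-J\|_2^2\in\{0,\dots,\Lambda-1\}.
$$
Two blocks belong to the same *class* if they have the same level and the same sum $I+J$. A class therefore consists of antipodal pairs on one sphere.

**Proposition 3.1.** *Each level contains at most $4^kg$ classes, and $\omega=2^{O(\sqrt{\log n})}$. If $(I,J)$ and $(I',J')$ are distinct blocks in a class of level $\ell$, then $I\ne I'$, $J\ne J'$, and the block $(I,J')$ has level less than $\ell$.*

Thus the $g^2$ blocks are partitioned into at most $\omega g$ matchings.

### 3.2 A Convenient Completion

Let $\Pi_\ell$ be the operator that keeps the entries of a matrix in cells of level $\ell$ and sets all others to zero. Define $\Pi_{<\ell}$ and $\Pi_{>\ell}$ in the same way. These operators act on tensors slice by slice, so they commute with mode-3 products.

If $\boldsymbol E$ is supported on level $\ell$, we call $\widetilde{\boldsymbol E}$ a *completion* of $\boldsymbol E$ when
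$$
\Pi_\ell\widetilde{\boldsymbol E}=\boldsymbol E,\qquad \Pi_{>\ell}\widetilde{\boldsymbol E}=\boldsymbol 0. \tag{1}
$$
No condition is placed on the lower levels.

**Theorem 3.2** (Completion)**.** *Let $\boldsymbol E\in\mathbb F^{n\times n}$ be supported on level $\ell$, and suppose that each of its blocks has rank at most $\rho$. Then $\boldsymbol E$ has a completion of rank at most $4^kg\rho$. If $\boldsymbol E$ is supported on a single class, it has a completion of rank at most $\rho$. Both can be computed in polynomial time.*

The rank of a matrix supported on one class is the sum of the ranks of its blocks. Completion reduces this sum to a maximum, which is where the saving comes from.

### 3.3 Masking Across Levels

A completion disturbs the lower levels in a way that depends on the noise. The next result shows that this does no harm. Let $\mathcal U$ be a uniform $n\times n\times n$ tensor, independent of everything else, and write $\mathcal U_\ell=\Pi_\ell\,\mathcal U$ and $\mathcal U_{<\ell}=\Pi_{<\ell}\,\mathcal U$.

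**Proposition 3.3** (Masking)**.** *Let $\mathcal X_0,\dots,\mathcal X_{\Lambda-1}$ be random tensors with $\Pi_{>\ell}\mathcal X_\ell=0$. Suppose that they are conditionally independent given a random variable $\Xi$, and that they can be sampled in polynomial time from $\Xi$. If a circuit $D$ has advantage $\alpha$ on $\sum_\ell\mathcal X_\ell$ and $\mathcal U$, then for some $\ell$ there is a circuit with advantage at least $\alpha/\Lambda$ on*
$$
(\Xi,\Pi_\ell\mathcal X_\ell)\qquad\text{and}\qquad(\Xi,\mathcal U_\ell).
$$
*Its size exceeds that of $D$ by at most a polynomial.*

It is therefore enough to make each $\mathcal X_\ell$ look uniform on its own level.

### 3.4 Algorithm

Fix integers $n=m_0\ge m_1\ge\dots\ge m_\tau$ and set $\eta_t=m_{t+1}^{-\delta}$. On each level, the sampler starts from $m_\tau$ uniform slices and uses LPN $\tau$ times to expand them to $n$ slices. All random choices are independent.

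**Algorithm 1.**

1. For each level $\ell=0,\dots,\Lambda-1$:
   - Draw $\mathcal X_{\ell,\tau}\in\mathbb F^{n\times n\times m_\tau}$ uniformly among the tensors supported on level $\ell$.
   - For $t=\tau-1,\dots,0$:
     - Draw a uniform matrix $\boldsymbol S_{\ell,t}\in\mathbb F^{m_t\times m_{t+1}}$.
     - Draw $\mathcal E_{\ell,t}\in\mathbb F^{n\times n\times m_t}$ with independent $\mathrm{Ber}(\eta_t)$ entries on level $\ell$ and zeros elsewhere.
     - Complete each slice of $\mathcal E_{\ell,t}$ by Theorem 3.2, taking $\rho$ to be the largest rank of its blocks. Call the result $\widetilde{\mathcal E}_{\ell,t}$.
     - Set
$$
\mathcal X_{\ell,t}=\mathcal X_{\ell,t+1}\times_3\boldsymbol S_{\ell,t}+\widetilde{\mathcal E}_{\ell,t}. \tag{2}
$$
2. Return $\mathcal Y=\sum_\ell\mathcal X_{\ell,0}$.

Suppose that every block of every slice of every $\mathcal E_{\ell,t}$ has at most $\rho_t$ nonzero entries. The initial tensor has rank at most $nm_\tau$. By Theorem 3.2, step (2) increases the rank by at most $m_t\cdot4^kg\rho_t$. Summing over the levels gives
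$$
R(\mathcal Y)\le\Lambda\,n\,m_\tau+\omega g\sum_{t=0}^{\tau-1}m_t\rho_t. \tag{3}
$$

### 3.5 Parameter Selection

Larger blocks give fewer classes but contain more noise. At the last expansion the noise rate is about $n^{-\delta}$, so a block of side $n^{\delta/2}$ contains only a few noisy entries. The earlier expansions are noisier, but they involve fewer slices. We take
$$
\tau=\lceil1/\varepsilon\rceil,\qquad\theta=\frac{\delta}{2\tau},\qquad \Delta=\lceil n^{\delta/2}\rceil,\qquad m_t=\lceil n^{1-t\theta}\rceil. \tag{4}
$$
With these values, both terms of (3) are at most $n^{2-\delta/2+\theta+o(1)}$.

## 4 Extension to General Codes

Algorithm 1 uses the uniformity of the LPN matrix in order to recurse. At the price of a smaller exponent, any linear code can be used instead.

**Assumption 2.** There are a polynomially bounded length $N=N(\kappa)\ge\kappa$, a noise rate $\eta=\eta(\kappa)$, and random matrices $\boldsymbol A\in\mathbb F^{N\times\kappa}$ with an arbitrary law, such that $(\boldsymbol A,\boldsymbol A\boldsymbol s+\boldsymbol e)$ and $(\boldsymbol A,\boldsymbol u)$ are indistinguishable. Here $\boldsymbol s$ and $\boldsymbol u$ are uniform, $\boldsymbol e\sim\mathrm{Ber}(\eta)^N$, and $\boldsymbol A,\boldsymbol s,\boldsymbol u,\boldsymbol e$ are independent.

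**Theorem 4.1.** *Under Assumption 2, let $\lambda=\max\{\eta,\ \kappa/N,\ 1/\kappa\}$. For $n=\kappa^2$ there are pseudorandom tensors of rank*
$$
2^{O(\sqrt{\log n})}\,n^2\sqrt\lambda .
$$
*Consequently, for every fixed $\gamma>0$:*

*(a) If $\lambda\le\kappa^{-\gamma}$, then for every $\varepsilon>0$ neither rank nor border rank can be approximated within $n^{\gamma/4-\varepsilon}$ in randomized polynomial time.*

*(b) If $\lambda\le2^{-(\log\kappa)^{1/2+\gamma}}$, then neither can be approximated within $2^{\sqrt{\log n}}$, and in particular within any constant, in randomized polynomial time.*

Part (a) covers sparse LPN with $\kappa^{1+\gamma}$ samples and inverse polynomial noise (Alekhnovich, 2003; see Dao and Jain, 2024, for a formulation). Part (b) covers ordinary LPN at noise rates larger than every inverse polynomial. Read in the other direction, the theorem says that a constant-factor approximation algorithm for tensor rank would give a distinguisher for every family of linear codes in this range.

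## 5 Discussion and Future Work

We have shown that, under LPN at any inverse polynomial noise rate, tensors of rank $n^{2-c}$ over a finite field can be indistinguishable from uniform tensors. This rules out constant-factor approximation of tensor rank, and it rules out natural proofs of nearly quadratic rank lower bounds. The proof combines a completion of low rank for block-sparse matrices with a hybrid argument that absorbs the completed entries.

Several questions remain open. Our results rest on an average-case assumption and do not prove NP-hardness. They concern fields of positive characteristic and say nothing about real or complex tensors. The largest factor we exclude is $n^{1/2-\varepsilon}$, whereas the factor $n$ is achievable; pseudorandom tensors of rank $n^{1+\varepsilon}$ would essentially close this gap. The overhead $2^{O(\sqrt{\log n})}$ prevents us from using LPN at a constant noise rate. Finally, our tensors have structured factors, and we do not know whether the same hardness follows from LPN for sums of independent uniform separable terms.

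---

# SUPPLEMENTARY MATERIAL

## S1 Theory and Proofs

We freely use randomized circuits as tests. By averaging, their random bits can be fixed without reducing the advantage.

### Completion and Masking

**Proof of Proposition 3.1.** The sum $I+J$ takes at most $(2b)^k$ values. Since $b\le2g^{1/k}$, this number is at most $4^kg$. Also $g^{1/k}\le2^{\sqrt{\log g}}$, so
$$
\omega=4^kkb^2\le 16\,k\cdot16^{\sqrt{\log g}}=2^{O(\sqrt{\log n})}.
$$

Now let $(I,J)$ and $(I',J')$ be distinct blocks of level $\ell$ with $I+J=I'+J'=c$. Either coordinate of a block in this class determines the other, so $I\ne I'$ and $J\ne J'$. Put $\boldsymbol d=I-J=2I-c$ and $\boldsymbol d'=I'-J'=2I'-c$. Then
$$
I-J'=\frac{\boldsymbol d+\boldsymbol d'}2,\qquad I-I'=\frac{\boldsymbol d-\boldsymbol d'}2.
$$
Both $\boldsymbol d$ and $\boldsymbol d'$ have squared norm $\ell$. The parallelogram law gives
$$
\|I-J'\|_2^2=\ell-\|I-I'\|_2^2<\ell. \qquad\square
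$$

**Proof of Theorem 3.2.** First suppose that $\boldsymbol E$ is supported on a single class $\mathcal C$ of level $\ell$. For each $(I,J)\in\mathcal C$, factor the block as $\boldsymbol E_{IJ}=\boldsymbol P_I\boldsymbol Q_J'$. Here both factors have $\rho$ columns, padded with zeros if necessary, and the prime denotes transposition.

By Proposition 3.1, each interval occurs at most once as a first coordinate in $\mathcal C$ and at most once as a second coordinate. Hence the $\boldsymbol P_I$ can be stacked into a matrix $\boldsymbol P\in\mathbb F^{n\times\rho}$, with zero rows on the unused intervals. Stack the $\boldsymbol Q_J$ into $\boldsymbol Q$ in the same way, and set $\widetilde{\boldsymbol E}=\boldsymbol P\boldsymbol Q'$. This matrix has rank at most $\rho$.

A block $(I,J')$ of $\widetilde{\boldsymbol E}$ can be nonzero only if $\mathcal C$ contains blocks $(I,J)$ and $(I',J')$. If these two blocks coincide, the block of $\widetilde{\boldsymbol E}$ equals $\boldsymbol E_{IJ}$. If they differ, then $(I,J')$ has level less than $\ell$ by Proposition 3.1. This proves (1).

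In general, write $\boldsymbol E$ as the sum of its restrictions to the at most $4^kg$ classes of level $\ell$, and add their completions. Condition (1) is linear, so the sum is a completion of $\boldsymbol E$. Only Gaussian elimination is needed to compute it. $\square$

**Proof of Proposition 3.3.** For $0\le\ell\le\Lambda$, define
$$
\mathcal H_\ell=\mathcal U_{<\ell}+\sum_{\ell'\ge\ell}\mathcal X_{\ell'} .
$$
Then $\mathcal H_0=\sum_\ell\mathcal X_\ell$ and $\mathcal H_\Lambda=\mathcal U$. So $D$ has advantage at least $\alpha/\Lambda$ on $\mathcal H_\ell$ and $\mathcal H_{\ell+1}$ for some $\ell$.

By hypothesis, $\mathcal X_\ell=\Pi_{<\ell}\mathcal X_\ell+\Pi_\ell\mathcal X_\ell$. Condition on $\Xi$ and on all the tensors $\mathcal X_{\ell'}$. The sum $\mathcal U_{<\ell}+\Pi_{<\ell}\mathcal X_\ell$ is then still uniform among the tensors supported below level $\ell$. Therefore
$$
\mathcal H_\ell\ \overset{d}{=}\ \mathcal U_{<\ell}+\Pi_\ell\mathcal X_\ell+\sum_{\ell'>\ell}\mathcal X_{\ell'},
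\qquad
\mathcal H_{\ell+1}=\mathcal U_{<\ell}+\mathcal U_\ell+\sum_{\ell'>\ell}\mathcal X_{\ell'} .
$$
On input $(\Xi,\mathcal Z)$, the new circuit draws a fresh $\mathcal U_{<\ell}$ and samples the $\mathcal X_{\ell'}$ with $\ell'>\ell$ from $\Xi$. It then applies $D$ to
$$
\mathcal U_{<\ell}+\mathcal Z+\sum_{\ell'>\ell}\mathcal X_{\ell'}.
$$
By conditional independence, this tensor has the law of $\mathcal H_\ell$ when $\mathcal Z=\Pi_\ell\mathcal X_\ell$. It has the law of $\mathcal H_{\ell+1}$ when $\mathcal Z=\mathcal U_\ell$. $\square$

### Pseudorandom Tensors

Throughout this part, Algorithm 1 is run with the parameters (4) and $n$ is large. We use
$$
n^{1-t\theta}\le m_t\le2n^{1-t\theta},\qquad n^{\delta/2}\le\Delta\le2n^{\delta/2},\qquad g\le2n^{1-\delta/2}. \tag{S.1}
$$
Since $\tau\theta=\delta/2<1/2$, every $m_t$ lies in $[\sqrt n,n]$.

**Lemma S1.** *With probability $1-\exp(-n^{\Omega(1)})$, the output satisfies $R(\mathcal Y)\le n^{2-\delta/2+\varepsilon}$.*

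*Proof.* Let $\mu_t=\Delta^2\eta_t$. By (S.1),
$$
\tfrac12\,n^{\delta\theta}\ \le\ \mu_t\ \le\ 4n^{\delta\theta(t+1)} .
$$
The number of nonzero entries in one block of one slice of $\mathcal E_{\ell,t}$ is binomial with mean at most $\mu_t$. By the Chernoff bound, it exceeds $2\mu_t$ with probability at most $e^{-\mu_t/3}$.

Each block belongs to one level, so there are at most $\tau n^3$ such counts in total. With the stated probability, (3) therefore holds with $\rho_t=\lfloor2\mu_t\rfloor$. Because $\delta<1$,
$$
m_t\rho_t\le16\,n^{1-t\theta+\delta\theta(t+1)}=16\,n^{1+\delta\theta-(1-\delta)t\theta}\le16\,n^{1+\theta}.
$$
Substituting into (3) gives
$$
R(\mathcal Y)\le2\Lambda\,n^{2-\delta/2}+32\,\tau\,\omega\,n^{2-\delta/2+\theta}.
$$
Finally, $\theta\le\varepsilon/2$, $\tau$ is constant, and $\Lambda\le\omega=n^{o(1)}$. $\square$

**Lemma S2.** *Suppose that a circuit has advantage $\beta>0$ on $\Pi_\ell\mathcal X_{\ell,0}$ and $\mathcal U_\ell$. Then, for some $\kappa\in[\sqrt n,n]$, a circuit larger by at most a polynomial in $n$ has advantage at least $\beta/(\tau n)$ on the two distributions of Assumption 1 in dimension $\kappa$.*

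*Proof.* Let $N_\ell\le n^2$ be the number of cells of level $\ell$. Arrange the entries of $\Pi_\ell\mathcal X_{\ell,t}$ on these cells as a matrix $\boldsymbol Y_t\in\mathbb F^{N_\ell\times m_t}$, with one column per slice. Arrange $\mathcal E_{\ell,t}$ as a matrix $\boldsymbol E_t$ in the same way. Applying $\Pi_\ell$ to (2) and using (1) gives
$$
\boldsymbol Y_t=\boldsymbol Y_{t+1}\boldsymbol S_{\ell,t}'+\boldsymbol E_t. \tag{S.2}
$$
The matrix $\boldsymbol Y_\tau$ is uniform, and the completed entries do not appear in (S.2).

Let $G_t$ be the law of $\boldsymbol Y_0$ obtained by drawing $\boldsymbol Y_t$ uniformly and running (S.2) from there. Then $G_\tau$ is the true law and $G_0$ is uniform. For some $t$, the circuit has advantage at least $\beta/\tau$ on $G_{t+1}$ and $G_t$. Put $\kappa=m_{t+1}$.

Under $G_{t+1}$, the matrix $\boldsymbol A=\boldsymbol Y_{t+1}$ is uniform in $\mathbb F^{N_\ell\times\kappa}$. The columns of $\boldsymbol Y_t$ are
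$$
\boldsymbol A\boldsymbol s_h+\boldsymbol e_h,\qquad h=1,\dots,m_t,
$$
where the $\boldsymbol s_h$ are independent and uniform and the $\boldsymbol e_h$ are independent with law $\mathrm{Ber}(\kappa^{-\delta})^{N_\ell}$. Under $G_t$, these columns are independent and uniform. Replace the columns by uniform ones, one at a time. For some $h$, the replacement of column $h$ is detected with advantage at least $\beta/(\tau m_t)\ge\beta/(\tau n)$.

Now take an LPN challenge in dimension $\kappa$. Since $N_\ell\le n^2\le\kappa^4$, we can keep its first $N_\ell$ rows; call them $(\boldsymbol A,\boldsymbol y)$. Form $\boldsymbol Y_t$ with uniform columns before position $h$, with $\boldsymbol y$ in position $h$, and with fresh noisy codewords of $\boldsymbol A$ after position $h$. Run (S.2) down to $\boldsymbol Y_0$ and apply the given circuit. The two cases of the challenge produce exactly the two adjacent hybrids. $\square$

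**Proof of Theorem 2.1.** Algorithm 1 runs in polynomial time, and Lemma S1 gives the rank bound.

By (1), (2) and downward induction on $t$, we have $\Pi_{>\ell}\mathcal X_{\ell,t}=0$. The tensors $\mathcal X_{\ell,0}$ are independent across levels. Hence Proposition 3.3 applies with $\Xi$ constant.

Suppose that polynomial-size circuits have advantage at least $n^{-C}$ on $\mathcal Y$ and $\mathcal U$ for infinitely many $n$. For each such $n$, Proposition 3.3 and Lemma S2 give a dimension $\kappa\in[\sqrt n,n]$ and an LPN distinguisher of size $\mathrm{poly}(n)$ with advantage at least $n^{-C}/(\Lambda\tau n)$. Since $n\le\kappa^2$, its size is polynomial in $\kappa$ and its advantage is at least an inverse polynomial in $\kappa$. Infinitely many values of $\kappa$ occur, which contradicts Assumption 1. $\square$

### Hardness

**Proof of Proposition 2.2.** We use the linear independence argument of Rónyai et al. (2001). Let $M=n^3$ and $r=\lfloor n^2/30\rfloor$. If $r=0$, the probability is $q^{-M}$ and there is nothing to prove. Otherwise let $p=3nr\le M/10$. Let $\varphi:\overline{\mathbb F}^{\,p}\to\overline{\mathbb F}^{\,M}$ be the cubic map that sends $r$ triples of vectors to the sum of their outer products.

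Let $Z$ be the set of points of $\mathbb F^M$ in the Zariski closure of the image of $\varphi$. These are exactly the tensors over $\mathbb F$ of border rank at most $r$. For $\boldsymbol z\in Z$, define
$$
f_{\boldsymbol z}(\boldsymbol x)=\prod_{a=1}^M\big(1-(x_a-z_a)^{q-1}\big).
$$
On $\mathbb F^M$, this polynomial is the indicator of $\boldsymbol z$.

The polynomials $f_{\boldsymbol z}\circ\varphi$ are linearly independent. Indeed, if $\sum c_{\boldsymbol z}f_{\boldsymbol z}\circ\varphi=0$, then $\sum c_{\boldsymbol z}f_{\boldsymbol z}$ vanishes on the image of $\varphi$. It therefore vanishes on the closure of the image, and evaluating at $\boldsymbol z\in Z$ gives $c_{\boldsymbol z}=0$.

These polynomials have $p$ variables and degree at most $d=3(q-1)M$. The function $x\mapsto(e(d+x)/x)^x$ is increasing, so
$$
|Z|\le\binom{d+p}{p}\le\Big(\frac{e(d+p)}{p}\Big)^p\le\big(e(30(q-1)+1)\big)^{M/10}\le(82q)^{M/10}.
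$$
For $q\ge2$ we have $(82q)^{1/10}/q\le164^{1/10}/2<0.84$. Dividing by $q^M$ completes the proof. $\square$

**Proof of Theorem 2.3.**

(a) Let $R^*$ be any of the quantities in the statement, so that $\underline R\le R^*\le R$. Let $\mathcal Y$ be given by Theorem 2.1 with $\varepsilon/2$ in place of $\varepsilon$. Run the approximation algorithm, and accept if its output is at most $n^2/30$.

On $\mathcal Y$, the output is at most $n^{2-\varepsilon/2}\le n^2/30$ with probability at least $2/3-o(1)$. On $\mathcal U$, Proposition 2.2 shows that the output exceeds $n^2/30$ with probability at least $2/3-o(1)$. The advantage is at least $1/3-o(1)$, contradicting Theorem 2.1.

(b) Since $(2-\delta/2)\cdot4/(4-\delta)=2$, we can choose $\varepsilon'>0$ such that
$$
(2-\delta/2+\varepsilon')\Big(\frac{4}{4-\delta}-\varepsilon\Big)<2 .
$$
Run the algorithm with $r=\lfloor n^{2-\delta/2+\varepsilon'}\rfloor$, stopping it at its polynomial time bound. Accept if it returns a correct decomposition with at most $n^2/30$ terms, which can be checked in polynomial time. This test accepts the tensor of Theorem 2.1 for $\varepsilon'$ with probability at least $2/3-o(1)$. By Proposition 2.2, it accepts $\mathcal U$ with probability $o(1)$, a contradiction.

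(c) Such circuits accept the tensor of Theorem 2.1 with negligible probability, and they accept $\mathcal U$ with probability at least $n^{-C}$, for infinitely many $n$. This contradicts indistinguishability. $\square$

### General Codes

**Proof of Theorem 4.1.** Note that $1/\kappa\le\lambda\le1$. Take $n=\kappa^2$ and $\Delta=\lceil\lambda^{-1/2}\rceil$. For $\kappa\ge2$,
$$
\Delta\le2\lambda^{-1/2}<n,\qquad g\le 2n/\Delta\le2n\sqrt\lambda,\qquad\Delta^2\eta\le4 .
$$

*Construction.* Divide the cells of each class into ordered groups of size $N$, allowing one shorter group per class. There are at most $n^2/N+\omega g$ groups in total.

Draw a single matrix $\boldsymbol A$. For a group $G$ and an index $v\le\kappa$, let $\boldsymbol A_{G,v}$ be the $n\times n$ matrix that carries the first $|G|$ entries of column $v$ of $\boldsymbol A$ on the cells of $G$ and is zero elsewhere. It is supported on one class, and its blocks have rank at most $\Delta$. By Theorem 3.2, it has a completion $\widetilde{\boldsymbol A}_{G,v}$ of rank at most $\Delta$.

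Draw independent uniform vectors $\boldsymbol s_{G,v}\in\mathbb F^n$. For each level $\ell$, draw $\mathcal E_\ell\in\mathbb F^{n\times n\times n}$ with independent $\mathrm{Ber}(\eta)$ entries on that level and zeros elsewhere. Complete it slice by slice, as in Algorithm 1, to obtain $\widetilde{\mathcal E}_\ell$. Define
$$
\mathcal X_\ell=\sum_{G\text{ of level }\ell}\ \sum_{v=1}^\kappa\widetilde{\boldsymbol A}_{G,v}\otimes\boldsymbol s_{G,v}+\widetilde{\mathcal E}_\ell,
\qquad
\mathcal Y=\sum_\ell\mathcal X_\ell .
$$

*Rank.* Let $\rho=\lceil\log^2n\rceil$. A block of a noise slice has at least $\rho$ nonzero entries with probability at most $(\Delta^2\eta)^\rho/\rho!\le4^\rho/\rho!$. This remains negligible after a union bound over at most $n^3$ pairs of a block and a slice. Outside that event, Theorem 3.2 gives
$$
R(\mathcal Y)\le\kappa\Delta\Big(\frac{n^2}{N}+\omega g\Big)+n\,\omega g\rho
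\le2n^2\sqrt\lambda+2\omega\kappa n+2\omega\rho\,n^2\sqrt\lambda .
$$
Here we used $\kappa/N\le\lambda$ and $\Delta g\le2n$. Since $\kappa n=n^2/\kappa\le n^2\sqrt\lambda$, the claimed bound follows.

*Indistinguishability.* Given $\boldsymbol A$, the tensors $\mathcal X_\ell$ are independent and can be sampled in polynomial time. They also satisfy $\Pi_{>\ell}\mathcal X_\ell=0$. Apply Proposition 3.3 with $\Xi=\boldsymbol A$.

By (1), the entries of $\Pi_\ell\mathcal X_\ell$ on a group $G$ in slice $h$ are the first $|G|$ coordinates of $\boldsymbol A\boldsymbol s+\boldsymbol e$. Here $\boldsymbol s=(\boldsymbol s_{G,v}(h))_{v\le\kappa}$ is uniform and $\boldsymbol e$ has law $\mathrm{Ber}(\eta)^N$. These secrets and noise vectors are independent across the at most $n^3$ pairs $(G,h)$.

Replace the corresponding vectors by uniform ones, one at a time, as in Lemma S2. At each step, all the other vectors can be sampled from $\boldsymbol A$. Advantage $\alpha$ on $\mathcal Y$ and $\mathcal U$ therefore yields advantage at least $\alpha/(\Lambda n^3)$ on the distributions of Assumption 2. Hence $\alpha$ is negligible.

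*Consequences.* The test used for Theorem 2.3(a) excludes every approximation factor that is $o\big(2^{-C\sqrt{\log n}}\lambda^{-1/2}\big)$, where $C$ is the constant in the rank bound. In case (a), we have $\lambda^{-1/2}\ge n^{\gamma/4}$. In case (b), we have $\log(\lambda^{-1/2})=\Omega\big((\log n)^{1/2+\gamma}\big)$. Both statements follow. $\square$
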